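\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cA}{\mathcal{A}}
\newcommand{\m}{\mathfrak{m}}\newcommand{\q}{\mathfrak{q}}\newcommand{\fl}{\mathfrak{l}}
\newcommand{\g}{\mathfrak{g}}\newcommand{\fb}{\mathfrak{b}}\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fsl}{\mathfrak{sl}}\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
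\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Sym}{Sym}

\title{On Jannsen's conjecture for Hecke characters of CM fields and ordinary automorphic Galois representations of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Jannsen's conjecture on the vanishing of $H^2$ for ordinary, strongly irreducible Galois representations attached to conjugate self-dual cusp forms on $\GL_n$ over a CM field $F$. The rank $n$ and the residual representation are arbitrary; we assume $p\nmid 2(n+2)$ and $\zeta_p\notin F$. The result applies to algebraic Hecke characters of CM fields and to symmetric powers of elliptic curves over totally real fields.
\end{abstract}

\tableofcontents

\section{Introduction}

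This paper proves Jannsen's vanishing conjecture for ordinary automorphic Galois representations of unitary type in every rank. We start from the classical case. Let $F$ be a number field and $S$ a finite set of places containing those above $p$.

\begin{theorem}[Soul\'e \cite{So}]\label{soule}
$H^2(G_{F,S},\Q_p(j))=0$ for every $j\ge2$.
\end{theorem}

This is a main input in the nontriviality of the Soul\'e characters. Its proof uses the finiteness of the even $K$-groups of rings of integers. Jannsen proposed the following generalization.

\begin{conjecture}[{\cite[Conjecture 1]{Ja}}, case of negative weight]\label{jannsen}
Let $X/F$ be smooth and projective, with good reduction outside $S$. Then $H^2(G_{F,S},H^i(X_{\overline F},\Q_p(j)))=0$ for $j>i+1$.
\end{conjecture}

The conjecture is the missing hypothesis in several results. Kings \cite{Ki} needs it in his work on the Tamagawa number conjecture for CM elliptic curves. Ishii \cite{Is} shows that the elliptic Soul\'e character $\kappa_{\boldsymbol m}$ of a once-punctured CM elliptic curve over $K$ is nontrivial if $H^2(O_K[1/p],\Z_p(\boldsymbol m))$ is finite.

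For CM elliptic curves and modular forms, Euler systems give the vanishing for all but finitely many twists \cite{Ki,Ka}. They do not exclude exceptions, because a given twist lies outside the range of interpolation of the $p$-adic $L$-function. Further cases are known under regularity conditions on $p$ \cite{Ba,Is}. In higher rank, the closest results are the vanishing theorems for adjoint Selmer groups, which have weight zero \cite{NT1,AHTW}.

We give the cyclotomic character $\epsilon$ Hodge--Tate weight $-1$ and weight $-2$. A representation is \emph{strongly irreducible} if it is absolutely irreducible on every open subgroup. It is \emph{ordinary} if, at each $v\mid p$, it has a stable full flag whose graded characters have strictly increasing Hodge--Tate weights at every embedding of $F_v$.

In the next two theorems, $F$ is an imaginary CM field and $\pi$ is a regular algebraic, conjugate self-dual, cuspidal (RACSDC) representation of $\GL_n(\mathbb A_F)$, with $p$-adic Galois representation $r_\iota(\pi)$. We let $\eta$ be an algebraic character of $G_F$, and assume:
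\begin{equation}\label{hyp}
p\nmid 2(n+2),\qquad \zeta_p\notin F,\qquad r_\iota(\pi)\text{ is strongly irreducible}.
\end{equation}

\begin{theorem}\label{mainH2}
Suppose that $U=r_\iota(\pi)\otimes\eta$ is ordinary and that all its Hodge--Tate weights are $\le-2$. Then $H^2(G_{F,S},U)=0$ for every finite $S$ containing the $p$-adic and the ramified places.
\end{theorem}

The bound on the Hodge--Tate weights is the one satisfied in Conjecture \ref{jannsen}. We deduce the theorem from a case of the Bloch--Kato conjecture.

\begin{theorem}\label{main}
Suppose that $V=r_\iota(\pi)\otimes\eta$ has weight $w\ge2$ and that $V\oplus1\oplus\epsilon^{-w}$ is ordinary. Then $H^1_f(F,V)=0$.
\end{theorem}

A character is automatically ordinary and strongly irreducible. We obtain the following.

\begin{corollary}\label{cor}\hfill
\begin{enumerate}
\item Let $p\ge5$ and let $F$ be a CM field with $\zeta_p\notin F$. Then $H^2(G_{F,S},\eta)=0$ for every algebraic character $\eta$ with Hodge--Tate weights $\le-2$. Conjecture \ref{jannsen} holds in all degrees for abelian varieties with complex multiplication defined over $F$, and for Fermat hypersurfaces over $\Q$ of degree prime to $p$.
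\item Let $C$ be a non-CM elliptic curve over a totally real field $F$, with potentially ordinary or potentially multiplicative reduction above $p$. Then $H^2(G_{F,S},\Sym^kV_p(C)(j))=0$ if $j\ge2$ and $p\nmid2(k+3)$. Conjecture \ref{jannsen} holds for $C^r$ if $p>r+3$.
\item Under \eqref{hyp}, every ordinary $r_\iota(\pi)\otimes\eta$ satisfies the weak Leopoldt conjecture over the cyclotomic $\Z_p$-extension: its second Iwasawa cohomology module is torsion.
\item In the setting of \cite{Is}, $\kappa_{\boldsymbol m}$ is nontrivial for every $\boldsymbol m\ge(2,2)$ with $m_1\equiv m_2\bmod|O_K^\times|$.
\end{enumerate}
\end{corollary}

\begin{remark}
We do not treat non-ordinary representations, nor twists $V$ with a Hodge--Tate weight $0$. The second restriction excludes the characters $\kappa_{(m,1)}$ and $\kappa_{(1,m)}$.
\end{remark}

Here is the idea of the proof. Write $V=\Hom(\psi,B)$ with $B$ conjugate self-dual, and put $\rho_0=\psi\oplus B\oplus\psi^{-c}$. This representation is not pure. We show that a nonzero Selmer class forces $\rho_0$ to deform to a generically irreducible ordinary family. After a tensor product and a base change, this family comes from a Hida family on a definite unitary group. But such a Hida family cannot have this impure specialization in classical weight. The argument reverses Ribet's method, as developed in \cite{BC}, where families produce Selmer classes.

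The family is always residually reducible, and it does not satisfy the hypotheses of \cite{T2,ANT}. We therefore prove a lifting theorem suited to it. Several ingredients are borrowed. The use of Grothendieck's connectedness theorem in deformation theory is due to Skinner--Wiles \cite{SW}. Hensel-type lifting with a constant that depends only on the image appears in \cite{FKP} and, in rank two, in Thorne's modularity by close approximation \cite{T3}. Patched Galois groups appear in Dotto--Thorne \cite{DT}, who attribute to Pan the idea of working at primes above the closed point of the local rings. We also use Taylor's Ihara avoidance \cite{Ta} and Thorne's Taylor--Wiles places \cite{T1}. The auxiliary tensor factor is inspired by Harris's trick (see \cite{BLGGT}).

Section \ref{S2} sets up ordinary families. Section \ref{S3} constructs a family from a Selmer class, and Section \ref{S4} proves the lifting theorem. In Section \ref{S5} we enlarge the monodromy by tensor products and complete the proofs.

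\section*{Notations}

{\bf Coefficients.} The prime $p$ is odd and $\iota\colon\overline\Q_p\cong\mathbb C$ is fixed. We write $E$ for a finite extension of $\Q_p$, enlarged when necessary, and $\cO,\varpi,k$ for its ring of integers, a uniformizer and its residue field. The length of a module is denoted by $\ell$.

{\bf CM fields.} For a CM field $F$, we write $F^+$ for its maximal real subfield, $d=[F^+:\Q]$, and $c\in G_{F^+}$ for a complex conjugation. We put $\psi^{-c}=(\psi^c)^{-1}$ and fix an algebraic character $\theta$ with $\theta\theta^c=\epsilon$ \cite[Lemma A.2.5]{BLGGT}. Solvable totally real extensions of $F^+$ exist with finitely many prescribed completions, linearly disjoint from any given finite extension \cite[Lemma 4.1.2]{CHT}.

{\bf Weights.} The weight of a de Rham representation is the weight of its determinant divided by its rank. The representation $r_\iota(\pi)$ is pure at every finite place \cite[Theorem 2.1.1]{BLGGT}.

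\section{Preliminaries on ordinary families}\label{S2}

From now on $F$ is a CM field with $\zeta_p\notin F$, and every $p$-adic place of $F^+$ splits in $F$. The finite set $S$ of finite places of $F^+$ contains the $p$-adic places, those ramified in $F$, and at least one place prime to $p$. We put $G_S=G_{F^+,S}$. For a split place $v$ we fix a place of $F$ above it, with decomposition group $G_v$ and inertia group $I_v$.

\subsection{Points and families}

A \emph{polarized representation} of rank $N$ over $A$ is a continuous homomorphism
\[
r\colon G_S\to\GL_N(A)\rtimes\{1,\jmath\},\qquad \jmath g\jmath^{-1}={}^tg^{-1},
\]
which induces $\Gal(F/F^+)\cong\{1,\jmath\}$. Equivalently, it is a representation of $G_F$, unramified outside $S$, with a perfect symmetric pairing such that $\langle gx,cgc\,y\rangle=\langle x,y\rangle$. Every complex conjugation fixes a subspace of dimension $N(N-1)/2$ in $\ad r$. Irreducibility always refers to $G_F$ and to algebraically closed coefficients. By \cite[Theorem 2.1.1]{BLGGT}, $r_\iota(\pi)\otimes\theta^{n-1}$ is polarized.

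An \emph{ordinary structure} on $r$ consists of characters $\chi_{v,1},\dots,\chi_{v,N}$ of $I_v$, for each $v\mid p$, which factor through $O_{F_v}^\times$ and satisfy
\begin{equation}\label{ord}
\det(X-r(g))=\prod_i(X-\chi_{v,i}(g)),\qquad
\prod_{i=1}^N\bigl(r(g_i)-\chi_{v,i}(g_i)\bigr)=0
\end{equation}
for all $g,g_i\in I_v$. Suppose that $A$ is a local $\Q$-algebra and that the characters are distinct in its residue field. Then \eqref{ord} says that there is a flag with these graded characters. Indeed, idempotents $e_i$ in the image of $A[I_v]$ separating the characters satisfy $e_jr(g)e_i=0$ for $j>i$. The flag is unique, hence stable under $G_v$. We write $\fb_v\subset\ad r$ for its stabilizer.

A \emph{point} is a polarized representation over $E$ with an ordinary structure. We call it:
\begin{itemize}
\item \emph{regular} if all $\chi_{v,i}/\chi_{v,j}$ with $i\neq j$ have infinite order;
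\item \emph{classical} if the $\chi_{v,i}$ are locally algebraic, with Hodge--Tate weights strictly increasing in $i$ at each embedding (the successive differences are its \emph{gaps});
\item \emph{primitive} if the only $G_F$-stable subalgebras of its endomorphism algebra, over $\overline E$, are the scalars and the whole algebra;
\item \emph{dense} if it is regular and $\ad^0$ is irreducible.
\end{itemize}
The Zariski closure of the image of a dense point contains $\SL_N$, because the projective image is infinite. Dense implies primitive, and primitive implies irreducible.

A \emph{family} is a polarized representation with an ordinary structure over a complete Noetherian local $\cO$-flat domain $\cA$ with finite residue field, which has a regular point among its specializations. The regular points form a nonempty analytic open set, so they are Zariski dense. Primitivity and the irreducibility of $\ad^0$ are Zariski open conditions, by the properness of Grassmannians.

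Let $y$ be a regular point. Over a quadratic extension of $E$ it preserves a self-dual lattice, namely the midpoint of a stable lattice and its dual. So we may assume that $y$ is defined over $\cO$. Let $R_y$ classify the lifts of $y$, with their ordinary structures, to Artinian local $E$-algebras. It is the completion at $y$ of the analogous integral lifting ring \cite[\S2.3]{Kis}. Hence each prime of $R_y$ defines a family through $y$. The minimal primes define the \emph{components through $y$}, and every family through $y$ is a specialization of a component.

We put
\[
t(y)=\dim\ker\Bigl(H^1(G_S,\ad y)\to\bigoplus_{v\mid p}H^1(G_v,\ad y/\fb_v)\Bigr).
\]

\begin{lemma}\label{pres}
There is a presentation $R_y=E[[x_1,\dots,x_a]]/(f_1,\dots,f_b)$ with $a-b\ge N^2+Nd$.
\end{lemma}

\begin{proof}
Let $h^i$ be the Betti numbers of the fibre of $R\Gamma(G_S,\ad y)\to\bigoplus_{v\mid p}R\Gamma(G_v,\ad y/\fb_v)$. Obstruction theory gives $a=N^2-h^0+h^1$ and $b\le h^2$. Since $S$ contains a place prime to $p$, the map $H^2(G_S,\ad y)\to\bigoplus_{v\mid p}H^2(G_v,\ad y)$ is onto by Poitou--Tate duality. So $h^3=0$. The Euler characteristic formulas give $h^1-h^0-h^2=dN(N+1)/2-dN(N-1)/2$.
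\end{proof}

\subsection{Hida theory}\label{hida}

Suppose in addition that $F/F^+$ is unramified at all finite places and that $d$ is even. Let $G$ be the unitary group in $N$ variables which is compact at infinity and quasi-split at all finite places. Fix a sufficiently small tame level, hyperspecial at the inert places. Let $\Lambda$ be the completed group algebra of $\prod_{v\mid p}(O_{F_v}^\times)^N$.

The ordinary Hecke algebra $\T$, generated over $\Lambda$ by the unramified Hecke operators, is reduced and finite over $\Lambda$. Each of its irreducible components surjects onto a component of $\Spec\Lambda$. It carries a determinant of $G_F$ in the sense of \cite{Ch}, together with characters $\chi_{v,i}$ \cite[\S2]{Ge}. We twist these by $\theta^{N-1}$ to make the determinant conjugate self-dual.

A family or a point is \emph{pro-modular} if its determinant and its characters come from a homomorphism from $\T$, for some tame level. It is \emph{potentially pro-modular} if this holds over some CM extension of $F$.

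The next statement combines the control theorem \cite[\S2]{Ge}, base change and descent \cite[\S5]{La}, the classification of the discrete spectrum \cite{MW}, and purity.

\begin{proposition}\label{class}
A point of $\T$ with classical characters has Galois representation
\[
\bigoplus_i\ \bigoplus_{j=0}^{n_i-1}r_i(-j),\qquad r_i\text{ pure of weight }1-n_i.
\]
If this representation is irreducible, it is $r_\iota(\Pi)\otimes\theta^{N-1}$ for an $\iota$-ordinary RACSDC representation $\Pi$. Conversely, such a $\Pi$, unramified at the inert places, gives a point of $\T$ at every level at which it has fixed vectors.
\end{proposition}

\begin{lemma}\label{rigid}
Let $y$ be classical and strongly irreducible. Suppose that $y\otimes\theta^{1-N}$ comes from a RACSDC representation over some CM extension of $F$. Then $t(y)=Nd$, and $R_y$ is formally smooth over the completed local ring of $\Lambda$ at $y$.
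\end{lemma}

\begin{proof}
The derived group of the identity component of the monodromy group of $y$ is irreducible. It contains regular semisimple elements, because the Hodge--Tate weights are distinct. So the image of $G_{F(\zeta_{p^\infty})}$ is enormous, and $H^1_f(F^+,\ad y)=0$ by \cite[Theorem A]{NT1}; the vanishing descends from the extension. By purity, the group $H^1_{g,S}$ of classes that are de Rham at $p$ and unrestricted elsewhere in $S$ also vanishes \cite[\S1]{NT1}.

An ordinary first-order deformation with constant $\chi_{v,i}$ is de Rham \cite[\S3]{Ge}. Hence the space defining $t(y)$ injects into the tangent space of $\Lambda$, which has dimension $Nd$. Lemma \ref{pres} gives both assertions.
\end{proof}

\section{From a Selmer class to an irreducible family}\label{S3}

Let $V$ be as in Theorem \ref{main}. Restriction to a finite extension is injective on $H^1_f$. After a solvable base change, we may therefore assume that $F$ is as in Section \ref{S2} and that $d\ge2$. Put
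\[
B=r_\iota(\pi)\otimes\theta^{n-1},\qquad\psi=\theta^{n-1}\eta^{-1},\qquad\rho_0=\psi\oplus B\oplus\psi^{-c},\qquad N=n+2.
\]
Then $V=\Hom(\psi,B)$, and the three summands have weights $-w$, $0$, $w$. We polarize $\rho_0$ by pairing $\psi$ with $\psi^{-c}$.

The line $\Hom(\psi,\psi^{-c})\subset\ad\rho_0$ is stable under $G_S$. Let $\mu$ be its character. It is totally odd, and $\mu\epsilon^w$ has finite order. Since $\rho_0=\psi\otimes(1\oplus V\oplus\mu)$ on $G_F$, the hypothesis of Theorem \ref{main} says that $\rho_0$ is a classical point.

\begin{lemma}\label{corner}
The fibre of $R\Gamma(G_S,\mu)\to\bigoplus_{v\mid p}R\Gamma(G_v,\mu)$ is acyclic. A class in $H^1(G_{F,S},\mu)$ that vanishes at all $p$-adic places of $F$ is zero.
\end{lemma}

\begin{proof}
The local complexes at $v\nmid p$ are acyclic, because $\mu$ has weight $2w>0$. So the fibre is dual to $R\Gamma(G_S,\mu^{-1}(1))$. The character $\mu^{-1}(1)$ is a finite order twist of $\Q_p(w+1)$, so its $H^0$ vanishes, and its $H^2$ vanishes by Theorem \ref{soule}. It is totally even, so its $H^1$ vanishes too. The second assertion follows from Theorem \ref{soule} over $F$ and Poitou--Tate duality.
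\end{proof}

\begin{proposition}\label{family}
If $H^1_f(F,V)\neq0$, there is a family through $\rho_0$ whose generic member is primitive on every open subgroup of $G_F$.
\end{proposition}

\begin{proof}
Let $X=\Spec R_{\rho_0}$. Let $X^+$ (resp.\ $X^-$) be the locus where the line $\psi$ (resp.\ $\psi^{-c}$) lifts to a $G_F$-stable line. These are closed subschemes, because $\rho_0$ is multiplicity free.

\emph{Step 1: neither of $X^\pm$ contains the other.} Since $\mu^{-1}$ is totally odd, $H^1(G_S,\mu^{-1})\ne0$. Put $t$ times a nontrivial cocycle in the corner $\Hom(\psi^{-c},\psi)$, which lies in every $\fb_v$. This gives an $E[[t]]$-point of $X^+$ that is not in $X^-$.

Let $P$ be the unipotent radical of the stabilizer of the flag $\psi^{-c}\subset\psi^{-c}\oplus B$. It is a central extension of $\Ind_F^{F^+}V$ by $\mu$. A nonzero class $x\in H^1_f(F,V)$ gives a cocycle of $G_S$ with values in $P/\mu$.

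Let $v\mid p$, and let $P_v\subset P$ be the subgroup preserving the ordinary flag. It meets $\mu$ trivially. The quotient of $\Ind V$ by the image of $P_v$ has only positive Hodge--Tate weights, so its local $H^1_f$ is zero. Hence $x|_{G_v}$ lifts to a cocycle with values in a conjugate of $P_v$.

The obstruction to lifting $x$ to $P$, compatibly with these local lifts, lies in $H^2$ of the complex in Lemma \ref{corner}. So a lift exists, and it defines an ordinary polarized representation. Conjugating it by $\mathrm{diag}(t^{-1},1,t)$ gives an $E[[t]]$-point of $X^-$. This point is not in $X^+$, since $x\neq0$.

\emph{Step 2: $X\neq X^+\cup X^-$.} On $X^+\cap X^-$ the representation is a direct sum of lifts of $\psi$, $B$ and $\psi^{-c}$. We have $h^0(G_S,\ad\rho_0)=1$, so the tangent space of this intersection has dimension at most
\[
(N^2-1)+h^1(G_{F,S},E)+t(B).
\]
Since $d\ge2$, the field $F$ has a unit of infinite order, so $h^1(G_{F,S},E)\le2d-1$ by class field theory. Also $t(B)=nd$ by Lemma \ref{rigid}. Hence
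\[
\dim(X^+\cap X^-)\le N^2+Nd-2.
\]
Grothendieck's connectedness theorem \cite[XIII, 2.1]{SGA2} says the following. If the spectrum of $E[[x_1,\dots,x_a]]/(f_1,\dots,f_b)$ is the union of two proper closed subsets, then their intersection has dimension at least $a-b-1$. Here $a-b-1\ge N^2+Nd-1$ by Lemma \ref{pres}, which proves the claim.

\emph{Step 3: primitivity.} Choose an $E[[t]]$-point $r$ of $X$ that lies in neither $X^+$ nor $X^-$. We allow finite extensions of $E((t))$ throughout.

Suppose that $r[1/t]$ is reducible. A proper saturated stable submodule reduces to a partial sum of $\psi$, $B$, $\psi^{-c}$. Pass to the orthogonal complement if necessary. Since $r\notin X^\pm$, we find that $r$ has a direct summand $r'$ lifting $\psi\oplus\psi^{-c}$.

At every $p$-adic place of $F$, the line $\psi$ lifts uniquely to a stable line of $r'$, by ordinarity. So the obstruction to lifting a global stable line from $r'\bmod t^j$ to $r'\bmod t^{j+1}$ is a class in $H^1(G_{F,S},\mu)$ that vanishes above $p$. It is zero by Lemma \ref{corner}. Thus $r\in X^+$, a contradiction.

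So $r[1/t]$ is irreducible. On an open normal subgroup, its constituents are permuted transitively by $G_F$. Exactly one of them, occurring once, specializes to a representation containing $\psi$. Hence $r[1/t]$ is strongly irreducible.

A subalgebra stable under an open subgroup $H$ is therefore simple, and a nontrivial one gives a nontrivial tensor decomposition. The two projective factors have bounded image, so they preserve lattices. Reducing, we get a representation $V_1\otimes V_2$ of $H$ with semisimplification $\rho_0$, where the $V_i$ are representations of dimension $\ge2$ of a central extension of $H$.

Choose irreducible constituents $V_i'$ such that $V_1'\otimes V_2'$, which is semisimple, contains $\psi$. Then $\psi^{-1}\otimes V_1'\otimes V_2'\cong\End V_1'$ is self-dual. Its constituents are among $1$, $V$, $\mu$, which have weights $0$, $w$, $2w$. So it is the trivial character, and both $V_i'$ are lines. Each $V_i$ then has at least two constituents, and $\rho_0|_H$ has at least four. But it has three.

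The kernel of $R_{\rho_0}\to E[[t]]$ defines the required family.
\end{proof}

\section{Pro-modularity of dense families}\label{S4}

\begin{theorem}\label{lift}
Let $\cA$ be a family of rank $M$, with $p\nmid M$, which has a dense point $\rho$. Assume the following.
\begin{enumerate}
\item There is a dense, classical, pro-modular point $\rho'$ with $\bar\rho'^{\,\mathrm{ss}}\cong\bar\rho^{\,\mathrm{ss}}$ on $G_F$.
\item Some element of $\bar\rho(G_{F(\zeta_p)})$ has at least two distinct eigenvalues.
\end{enumerate}
Then $\cA$ is potentially pro-modular.
\end{theorem}

We join $\rho$ and $\rho'$ by an approximate family, obtained from an embedding problem. We then lift it to an exact family in the patched deformation space. This exact family passes through a smooth point of characteristic $p$, where Ihara avoidance applies.

\subsection{A uniform bound}

We first arrange that $\rho$ and $\rho'$ have the same polarized reduction $\bar r$. A self-dual reduction that is not semisimple has a stable isotropic subspace. Conjugating by a suitable cocharacter, evaluated at a root of $\varpi$, replaces it by the associated graded representation. So both reductions can be made semisimple. Two symmetric pairings on the same representation over $\overline k$ differ by a self-adjoint automorphism. This automorphism has a square root which is a polynomial in it, so the pairings are conjugate.

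We apply the same conjugation over the completion of $\cA[1/p]$ at $\rho$. By \cite[\S2.3]{Kis}, this replaces $\cA$ by a family lifting $\bar r$, with the same determinant and characters. We assume that $\zeta_{p^M}\in E$ and that $k$ contains all residual eigenvalues. Put
\[
\cO'=\cO\times_k\cO,\qquad A=\cO'[[s]],\qquad r_0=(\rho,\rho')\ \text{over }\cO'.
\]
Let $\m$ be the maximal ideal of $A$ and $\g=M_M(A)$. For an ideal $J\subset sA$ let $K(J)=1+J\g$. Let $\Gamma_0$ be the image of $G_{F^+}$ under $(r_0,\epsilon)$, and put $\Gamma=K(sA)\rtimes\Gamma_0$. Let $\Gamma_0'$ be the image of $G_F$, and put $\Gamma'=K(sA)\rtimes\Gamma_0'$.

We fix two elements $\sigma,z\in\Gamma_0'$.
\begin{itemize}
\item The element $\sigma$ has finite order prime to $p$, and $\zeta=\epsilon(\sigma)\neq1$. It exists because $\zeta_p\notin F$. We choose a basis in which it is diagonal.
\item The element $z$ has scalar matrix, and $\epsilon(z)\in1+p\Z_p$ is not $1$. It exists because $\rho$ and $\rho'$ are dense, so that the Lie algebra of their joint projective image is semisimple and has no abelian quotient.
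\end{itemize}
For $g\in\Gamma'$ and a residual eigenvalue $\alpha$ of $g$, let $e_{g,\alpha}\in A[g]$ be the idempotent lifting the projector onto the generalized $\alpha$-eigenspace.

\begin{lemma}\label{bound}
There is an integer $h\ge1$, depending only on $\Gamma$, with the following property. Let $J\subset sA$ be an ideal, $G$ a profinite group surjecting onto $\Gamma'/K(J)$, and $D$ a finite $A/J$-module. Put $W=\g\otimes_AD(1)$. Then $\m^h$ kills $H^0(G,W)$, and it kills the class of every cocycle $\phi\colon G\to W$ such that
\begin{equation}\label{undet}
\tr(e_{g,\alpha}\phi(g))=0\quad\text{for all $\alpha$ and all $g$ with $\epsilon(g)=1$}.
\end{equation}
\end{lemma}

\begin{proof}
Since $p\nmid M$, we have $\g=A\oplus\g^0$. Summing \eqref{undet} over $\alpha$ shows that $\tr\phi$ comes from the abelian group $\epsilon(G)$, which contains $\zeta$. So the scalar parts of $[\phi]$ and of $H^0$ vanish.

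Let $\mathcal E\subset\g$ be the span of the $e_{g,\alpha}$ with $\epsilon(g)=1$. It is stable under $\Gamma'$ and contains $1$. It contains a nontrivial idempotent, by assumption (2) applied to the prime-to-$p$ part of the given element. At every nonmaximal prime of $A$, the fibre of $\g^0$ is irreducible under $\Gamma'$. Indeed, either the prime is $\rho$ or $\rho'$, or the image of $K(sA)$ is Zariski dense in $\GL_M$. Hence $\mathcal E\supset\m^{h_1}\g$ for some $h_1$.

If $u\in G$ maps to $1$, comparing \eqref{undet} for $g$ and $ug$ gives $\m^{h_1}\phi(u)=0$. So the multiples of $\phi$ by $\m^{h_1}$ are cocycles of $\Gamma'/K(J)$. It remains to kill $H^i(\Gamma',\g^0\otimes D(1))$, for $i=0,1$, by fixed powers of $p$ and of $s$. The central element $z$ gives the power of $p$.

Let $\phi$ be a cocycle of $\Gamma'$, and let $T\subset K(sA)$ be the diagonal subgroup. The abelian group $T\langle\sigma\rangle$ has no cohomology on the diagonal part of $W$, and its cohomology on each root space is killed by $s$. After multiplying by $s$ and subtracting a coboundary, we may assume that $\phi$ vanishes on $T\langle\sigma\rangle$. Then $\phi(tut^{-1})=t\phi(u)$ for $t\in T\langle\sigma\rangle$.

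Fix a root $\gamma$, with root elements $u(a)$ for $a\in sA$. Filter $W$ in $M^2$ steps so that the $u(a)$ act trivially on the graded pieces. Each piece is a copy of $D$ on which $T\langle\sigma\rangle$ acts by $\beta\epsilon$, where $\beta$ is a root or is trivial. Consider an additive map $f\colon s^jA\to D$ with
\[
f(\gamma(t)a)=\beta(t)\epsilon(t)f(a)\qquad(t\in T\langle\sigma\rangle).
\]
We claim that $s^2f$ vanishes on $s^{j+1}A$.

If $\beta\ne1,\gamma^{\pm1}$, take $t\in T$ with $\gamma(t)=1$ and $\beta(t)=(1+s)^{\pm1}$; this gives $sf=0$. In the other cases take $t\in T$ with $\gamma(t)=1+x$ for $x\in sA$, so that $f(xa)=(\beta(t)-1)f(a)$.
\begin{itemize}
\item If $\beta=1$, then $f(sa)=0$.
\item If $\beta=\gamma^{-1}$, comparing $x=s$ with $x=2s$ gives $s^2f=0$.
\item If $\beta=\gamma$, then $f(\gamma(\sigma)sa)=\gamma(\sigma)f(sa)$. Equivariance under $\sigma$ says that this is also $\zeta\gamma(\sigma)f(sa)$. So $f(sa)=0$.
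\end{itemize}
This proves the claim. Descending the filtration, we find that $s^{2M^2}\phi$ vanishes on $u(s^{M^2+1}A)$. This holds for every root, so $s^{2M^2}\phi$ vanishes on the normal subgroup $K(s^{M^2+1}A)$. Its values are therefore invariant under that subgroup. The invariants of this subgroup in $\g^0\otimes D$ are killed by $s^{M^2+1}$, which handles both $H^0$ and $H^1$.
\end{proof}

\subsection{An approximate family and its patched lifting ring}

Put $\sigma_a=\mathrm{diag}(1+s,\dots,1+s^M)\,\sigma z\in\Gamma'$. The element $\det(\Ad\sigma_a-\epsilon(\sigma_a))\in A$ is nonzero in both quotients $\cO$ of $A/sA$, and in the quotient $k[[s]]$ of $A$. Let $h'$ be its valuation in $k[[s]]$. Put $I_j=s\m^j$ and $j_0=4h+h'$.

By Shafarevich's theorem, every split embedding problem with finite nilpotent kernel over a number field has a proper solution \cite[\S9.6]{NSW}. The group $\Gamma/K(I_{j_0})$ is a split extension of $\Gamma_0$ by a finite $p$-group, and its Frattini subgroup is open. Applying the theorem to a large finite quotient gives a surjection
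\[
(r,\epsilon)\colon G_{F^+}\to\Gamma/K(I_{j_0})
\]
lifting $(r_0,\epsilon)$. Enlarge $S$ to contain the ramification of $r$ and $\theta$.

We now make a solvable totally real base change which preserves this surjectivity, and hence the constant $h$. We may arrange the following.
\begin{itemize}
\item The assumptions of Section \ref{hida} hold, and all places in $S$ split in $F$.
\item For $v\in S$, we have $r|_{G_v}=r_0|_{G_v}$, and $\bar r,\bar\theta,\bar\epsilon$ are trivial on $G_v$.
\item For $v\mid p$, we have $[F_v:\Q_p]>M(M+1)/2+1$.
\item For the other $v\in S$, we have $q_v\equiv1\bmod p^M$, the character $\theta$ is unramified, and $I_v$ acts unipotently on $\rho'$ and on $\cA$.
\end{itemize}
We replace $\Lambda$ by its local factor at the trivial residual characters. We also choose a split place $v_a\notin S$ whose Frobenius is close to $\sigma_a$ in $\Gamma/K(I_{j_0})$. It serves only to make the level sufficiently small.

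For $v\mid p$ let $R_v$ be Geraghty's ordinary lifting ring. A point of characteristic zero lies on it if it has a flag with the prescribed inertial characters. For the other $v\in S$, let $R_v^\nu$ classify the lifts on which inertia has characteristic polynomial $\prod_i(X-\nu_{v,i})$. We take either $\nu=1$, or $\nu=\nu_0$, a choice of pairwise distinct characters of $p$-power order at each place. Let $R^\nu_\loc$ be the completed tensor product of these rings. We have $R^1_\loc/\varpi=R^{\nu_0}_\loc/\varpi$.

Next we choose Taylor--Wiles places. Consider all cocycles of $G_S$ with values in $\g\otimes D(1)$, where $D$ is finite, $\m^{2h+1}D=0$, and the action is through $r$. They all factor through one finite Galois extension $L_1/F^+$, which we take to trivialize $r\bmod\m^{2h+1}$. Let $q$ be the number of pairs $(g,\alpha)$, where $g$ lies in the image of $G_{F(\zeta_{p^\infty})}$ in $\Gal(L_1/F)$ and $\alpha$ is an eigenvalue of $\bar r(g)$.

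For each $l\ge1$, let $Q_l$ contain one place $v\notin S\cup\{v_a\}$ for each such pair. We require $v$ to split in $F$, to have Frobenius $g$, and to satisfy $q_v\equiv1\bmod p^l$. Put $e_v=e_{\Frob_v,\alpha}$, and let $\Delta_v$ be the $p$-part of the multiplicative group of the residue field. At $v\in Q_l$ we impose the condition of \cite[\S4]{T1}:
\begin{equation}\label{TW}
\text{an element $\gamma\in I_v$ acts as }1+(\delta_v(\gamma)-1)e_v,\text{ for a character $\delta_v$ of $\Delta_v$.}
\end{equation}

Let $R_l^\nu$ be the $R^\nu_\loc$-algebra classifying polarized deformations of $\bar r$ that are unramified outside $S\cup Q_l$, satisfy \eqref{TW}, and are framed at each $v\in S$. These rings have bounded embedding dimension. Fix a nonprincipal ultrafilter on the indices $l$, and let $R^\nu_\infty$ be the inverse limit over $j$ of the ultraproducts of the $R_l^\nu/\m_{R_l^\nu}^j$.

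Given a finite $R^\nu_\infty$-module $D$, put $W=\ad\otimes D$. For almost all $l$, consider the fibre of
\[
R\Gamma(G_{S\cup Q_l},W)\oplus\bigoplus_{v\in Q_l}L_v\longrightarrow\bigoplus_{v\in S\cup Q_l}R\Gamma(G_v,W).
\]
Here $L_v$ is the sum of the unramified complex of the block diagonal part of $W$ for $e_v$, and of a copy of $D$ in degree one which accounts for $\delta_v$. Let $H^i(D)$ be the ultraproduct of its cohomology groups. The obstruction theory and duality of \cite[\S\S2.2--2.3]{CHT} give the following.

\begin{itemize}
\item[(O1)] The $H^i$ have long exact sequences and vanish for $i\neq1,2,3$. We have
\[
\ell H^1(D)-\ell H^2(D)+\ell H^3(D)=\delta\,\ell(D),\qquad\delta=q-dM(M-1)/2.
\]
\item[(O2)] $H^1(D)$ is the module of $R^\nu_\loc$-derivations of $R^\nu_\infty$ into $D$. Given an $R^\nu_\loc$-homomorphism from $R^\nu_\infty$, the obstruction to lifting it across a square-zero extension with finite kernel $D$ lies in $H^2(D)$, functorially in $D$. Here we use that \eqref{TW} is unobstructed over a given Artinian ring once $l$ is large.
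\item[(O3)] If $D$ is an $A/\m^{2h+1}$-module and the Galois action is through $r$, then $\m^h$ kills $H^2(D)$ and $H^3(D)$.
\end{itemize}
To check (O3), note that $H^3$ is dual to $H^0(G_S,\g\otimes D^\vee(1))$. Likewise $H^2$ is dual to the group of classes in $H^1(G_S,\g\otimes D^\vee(1))$ with $\tr(e_v\phi(\Frob_v))=0$ for all $v\in Q_l$. By the choice of $Q_l$ these classes satisfy \eqref{undet}, so Lemma \ref{bound} applies.

\subsection{An exact family through smooth points}

The local restrictions of $r_0$ make $A$ an $R^1_\loc$-algebra, through $\cO'$. Since $r|_{G_v}=r_0|_{G_v}$ for $v\in S$, the representation $r$ gives an $R^1_\loc$-homomorphism $\xi_{j_0}\colon R^1_\infty\to A/I_{j_0}$.

\begin{lemma}\label{hensel}
There is an $R^1_\loc$-homomorphism $\xi\colon R^1_\infty\to A$ congruent to $\xi_{j_0}$ modulo $I_{j_0-2h}$.
\end{lemma}

\begin{proof}
Suppose that $\xi_j\colon R^1_\infty\to A/I_j$ is congruent to $\xi_{j_0}$ modulo $I_{j_0-2h}$, where $j\ge j_0$. It suffices to construct $\xi_{j+1}$ congruent to $\xi_j$ modulo $I_{j-2h}$. Write $[a,b]=I_a/I_b$.

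The graded ring of $A$ is free over $k[\varpi,s]$, on generators of degrees $0$ and $1$. So for $i\ge2h$ the Koszul sequence $0\to I_{i-2h}\to I_{i-h}^{\oplus2}\to I_i\to0$ of $(\varpi^h,s^h)$ is exact. We obtain exact sequences
\begin{gather*}
0\to[j-2h,j-h+1]\to[j-h,j+1]^{\oplus2}\to[j,j+h+1]\to0,\\
0\to[j-3h,j-h+1]\to[j-2h,j+1]^{\oplus2}\to[j-h,j+h+1]\to0,
\end{gather*}
and the first is contained in the second. All these modules are killed by $\m^{2h+1}$, so (O3) applies to them.

Let $o\in H^2([j,j+h+1])$ be the obstruction to lifting $\xi_j$ to $A/I_{j+h+1}$. The left term of the first sequence is $\m^h$ times that of the second. Since $H^3$ is right exact and killed by $\m^h$, the inclusion of the left terms induces zero on $H^3$. Hence the image of $o$ in $H^2([j-h,j+h+1])$ comes from a pair $o_1,o_2\in H^2([j-2h,j+1])$.

The image of $o$ in $H^2([j-2h,j+1])$ is then $\varpi^ho_1+s^ho_2=0$. As $j\ge4h$, the ideal $[j-2h,j+1]$ has square zero. So this image is the obstruction to lifting $\xi_j\bmod I_{j-2h}$ to $A/I_{j+1}$, and $\xi_{j+1}$ exists.
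\end{proof}

Write $X^\nu=\Spec R^\nu_\infty$. At $s=0$ the map $\xi$ gives the points $\rho$ and $\rho'$ of $X^1$. The quotient $k[[s]]$ of $A$ gives a point $\q$ of the common special fibre of $X^1$ and $X^{\nu_0}$. It lies over the closed point of $\Spec R^\nu_\loc$. It is irreducible, because its image contains $1+sM_M(k[[s]])$ modulo $s^2$.

\begin{lemma}\label{jac}
Write $R_\infty^\nu=R^\nu_\loc[[x_1,\dots,x_a]]/J$. Let $x$ be one of $\rho,\rho'$ (with $\nu=1$) or $\q$. Locally at $x$, the ideal $J$ is generated by $a-\delta$ elements whose Jacobian matrix has rank $a-\delta$ at $x$.
\end{lemma}

\begin{proof}
Let $O$ be the valuation ring $\cO$ or $k[[s]]$ in which $x$ takes values. Let $u$ be its uniformizer and $D_j=O/u^j$. By (O3), $u^h$ kills $H^2(D_{2h+1})$ and $H^3(D_{2h+1})$. By right exactness and Nakayama's lemma, $u^h$ kills every $H^3(D_j)$.

Let $j>2h+1$ and $b\in H^2(D_j)$. Then $u^hb$ comes from some $b'\in H^2(D_{j-2h-1})$ under multiplication by $u^{2h+1}$. Moreover $u^hb'$ is the reduction of some $b''\in H^2(D_j)$. So $u^{2h}b=u^{2h+1}b''$. Nakayama's lemma shows that $u^{2h}$ kills $H^2(D_j)$. The long exact sequences bound the numbers of generators of $H^2(D_j)$ and $H^3(D_j)$ independently of $j$. By (O1), $\ell H^1(D_j)-\delta j$ is bounded.

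An element of $\Hom(J,D_j)$ defines a square-zero extension of $R_\infty^\nu$, which splits exactly when the element comes from a derivation. By (O2), the cokernel of the Jacobian map $D_j^a\to\Hom(J,D_j)$ is killed by $u^{2h}$, and its kernel is $H^1(D_j)$. Letting $j\to\infty$, we see that the Jacobian map over $\operatorname{Frac}O$ is surjective, with kernel of dimension $\delta$. This is the assertion.
\end{proof}

Lemmas \ref{hensel} and \ref{jac} survive a finite extension of coefficients. We make one, so that the components of $\Lambda$ and of the local rings are geometrically irreducible.

\begin{corollary}\label{comp}\hfill
\begin{enumerate}
\item Every irreducible component of $X^1$ through $\rho$ or $\rho'$ contains $\q$.
\item Let $C\subset\Spec R^\nu_\loc$ be irreducible and closed. Its preimage in $X^\nu$ has exactly one irreducible component $\widetilde C$ through $\q$. It dominates $C$ and has dimension $\dim C+\delta$.
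\end{enumerate}
\end{corollary}

\begin{proof}
(1) The completed local ring of $X^1$ at $\rho$ is a power series ring over that of $\Spec R^1_\loc$. So every component through $\rho$ contains the germ of the fibre over the image of $\rho$. One of the two components $\Spec\cO[[s]]$ of $\Spec A$ maps into this fibre and passes through both $\rho$ and $\q$. The argument for $\rho'$ is the same.

(2) Write $C=\Spec O_C$, and let $O_C'$ be the normalization of $O_C$. It is local with finite residue field. Since $k$ is algebraically closed in $k((s))$, the ring $(O_C'[[x_1,\dots,x_a]]/J)_\q$ is local. By Lemma \ref{jac} it is flat over $O_C'$, with regular closed fibre. The map from $O_C'$ is thus formally smooth, hence regular \cite{An}. So this ring is normal, and in particular a domain. The corresponding ring over $O_C$ is flat over $O_C$ and embeds in it, so it is a domain too. It is cut out by a regular sequence of length $a-\delta$, which gives the dimension.
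\end{proof}

\subsection{The support of the patched module}

We use two groups of standard facts. The first is \cite[Proposition 3.14]{T2}, \cite[Proposition 3.1]{Ta} and \cite[\S3]{T1}, combined by \cite[Lemma 3.3]{BLGHT}.

\begin{itemize}
\item[(L)] Let $\fl$ be a minimal prime of $\Lambda$. The irreducible components of $\Spec R^\nu_\loc/\fl$ have characteristic zero and dimension $1+M^2|S|+dM(M+1)/2$. For $\nu=\nu_0$ there is only one. For $\nu=1$, each irreducible component of the special fibre lies in exactly one of them.
\end{itemize}

Let $H^\nu$ be the dual of the space of ordinary forms on $G$, localized at $\bar r$. We take Iwahori level with character $\nu$ at the places of $S$ prime to $p$, and a torsion-free level at $v_a$. Let $H^\nu_l$ be its analogue with the parahoric levels and projectors of \cite[\S5]{T1} at $Q_l$. The second group of facts comes from \cite[\S\S2, 4]{Ge} and \cite[Propositions 5.9, 5.12 and \S8]{T1}.

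\begin{itemize}
\item[(H)] The module $H^\nu_l$ is finite free over $\Lambda[\prod_{v\in Q_l}\Delta_v]$, with coinvariants $H^\nu$, and $H^1_l/\varpi\cong H^{\nu_0}_l/\varpi$ compatibly with Hecke operators. The Galois representations at classical points with large gaps satisfy \eqref{ord}, \eqref{TW} and the conditions defining the $R^\nu_v$.
\end{itemize}
The arguments for (H) use only residual characteristic polynomials and the genericity of local components. Genericity holds when the gaps exceed one, since then all $n_i=1$ in Proposition \ref{class}. So they apply to our reducible $\bar r$.

Patching gives modules $H^\nu_\infty$, finite free over $S_\infty=\Lambda[[\Z_p^q]]$, whose $\Z_p^q$-coinvariants are $H^\nu$. We patch the Galois groups as well (cf.\ \cite{DT}). In $G_{S\cup Q_l\cup\{v_a\}}$, replace $\ker\bar r$ by its maximal pro-$p$ quotient. The resulting groups have boundedly many generators. Take their quotients by the terms of the Frattini series of $\ker\bar r$, then ultraproducts, and then the inverse limit. This gives a finitely generated profinite group $\Phi$. It receives $c$, the groups $G_v$ for $v\in S\cup\{v_a\}$, and the Frobenius and inertia elements at the Taylor--Wiles places.

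Let $\Phi'\subset\Phi$ be the subgroup corresponding to $F$. The patched Hecke algebra is generated over $S_\infty$ by the coefficients of a determinant of $\Phi'$. Let $\mathcal X$ be the space of $S$-framed polarized deformations of $\bar r$ to $\Phi$ over $S_\infty$, with no local conditions. It contains $X^\nu$ as a closed subscheme.

Let $Y^\nu\subset\mathcal X$ be the closed set of points whose determinant and $S_\infty$-structure lie in the support of $H^\nu_\infty$. The sets $Y^1$ and $Y^{\nu_0}$ have the same special fibre.

Call a point of $\mathcal X$ \emph{good} if it is irreducible, is unramified at $v_a$, and satisfies $\det(\Ad\Frob_{v_a}-q_{v_a})\neq0$. The points $\rho$, $\rho'$, $\q$ are good, by the choices of $v_a$ and $j_0$. A generization of a good point is good: unramifiedness follows from the tame relation and Nakayama's lemma.

\begin{lemma}\label{supp}
Let $x\in Y^\nu$ be good, and suppose that it lies over $V(\fl)$ for a minimal prime $\fl$ of $\Lambda$. Then $x$ lies on an irreducible closed subset of $X^\nu\cap Y^\nu$, over $V(\fl)$, of dimension $\dim R^\nu_\loc+\delta$.
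\end{lemma}

\begin{proof}
Choose an irreducible component $Z$ of the support of $H^\nu_\infty/\fl$ containing the image of $x$. By freeness it dominates $\Spec S_\infty/\fl$, and $\dim Z=1+Md+q$.

The Cayley--Hamilton algebra of $\Phi'$ over $Z$ is finite \cite[Proposition 3.6]{WE}. It carries the involution $g\mapsto cg^{-1}c$. So its framed representations with the given determinant, together with a compatible perfect symmetric pairing, form a scheme $\mathfrak R$ of finite type over $Z$.

Over the irreducible locus of $Z$ this algebra is Azumaya \cite[Corollary 2.23]{Ch}. The involution is orthogonal there, because it is so at $x$. Over this locus, $\mathfrak R$ is therefore smooth, with geometrically irreducible fibres of dimension $M^2$. Take the closure of this open part of $\mathfrak R$. It contains the image of $x$, and hence $\bar r$. By the dimension formula and excellence, its completion at $\bar r$ is equidimensional of dimension $\dim Z+M^2$, and each component dominates $Z$. Adding the other framings, we get an irreducible closed set $\widetilde Z\subset Y^\nu$ through $x$, of dimension
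\[
1+Md+q+M^2|S|=\dim R^\nu_\loc+\delta .
\]

It remains to check that its generic point lies in $X^\nu$. That point is good, so it is unramified at $v_a$. The conditions on characteristic polynomials hold in the reduced Hecke algebras by (H), and they pass to the limit. The remaining conditions in \eqref{ord} and \eqref{TW} are matrix identities $P=0$. The corresponding identities $\tr(gP)=0$, for all $g$, pass to the limit in the same way. At an irreducible point they imply $P=0$. Finally, the generic point dominates $\Lambda/\fl$, so it has characteristic zero and distinct $\chi_{v,i}$. By \eqref{ord} it has the required flags.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lift}]
By Proposition \ref{class} and solvable base change, $\rho'\in Y^1$. By Corollary \ref{comp}, every component of $X^1$ through $\rho'$ contains $\q$ and has dimension at most $\dim R^1_\loc+\delta$. So the set given by Lemma \ref{supp} for $x=\rho'$ is such a component. Hence $\q\in Y^1$, and therefore $\q\in Y^{\nu_0}$.

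Let $\fl$ be any minimal prime of $\Lambda$. The point $\q$ lies over $V(\fl)$. By Lemma \ref{supp}, Corollary \ref{comp} and (L), the set $Y^{\nu_0}$ contains $\widetilde C_\fl$, where $C_\fl=\Spec R^{\nu_0}_\loc/\fl$.

Now let $C$ be a component of $\Spec R^1_\loc/\fl$, and let $C_0$ be a component of its special fibre. Then $C_0\subset C_\fl$. So $\widetilde C_0$ lies in $Y^{\nu_0}$, and hence in $Y^1$. Apply Lemma \ref{supp} to its generic point, which is good. The resulting set passes through $\q$. By its dimension, it is $\widetilde C'$ for a component $C'$ of $\Spec R^1_\loc/\fl$ containing $C_0$. By (L), $C'=C$.

Thus $Y^1$ contains every component of $X^1$ through $\q$, and hence every component through $\rho$. In particular it contains the image of $\Spec\cA$. The characters $\delta_v$ are trivial on $\cA$. So the determinant and characters of $\cA$ lie in the support of the $\Z_p^q$-coinvariants of $H^1_\infty$, that is, in the support of the Hida module for $\nu=1$. This is pro-modularity.
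\end{proof}

\section{Vanishing of Selmer groups}\label{S5}

\subsection{Deforming a tensor product}

The tensor product of two regular points has a natural ordinary structure. We order its characters first by the index of the second factor.

\begin{lemma}\label{tensor}
Let $\rho$ be a primitive regular point of rank $N\ge2$, and $\tau$ a dense point of rank $m>N$. Suppose that $y=\rho\otimes\tau$ is regular and that $t(\rho)+t(\tau)<Nmd$. Then every component through $y$ has a dense point.
\end{lemma}

\begin{proof}
Since $N^2<m^2-1$, Goursat's lemma shows that the monodromy Lie algebra of $y$ contains $1\otimes\fsl_m$.

Let $\mathcal T\subset\Spec R_y$ be the locus where $G_F$ normalizes a conjugate, lifting the given one, of the subalgebra $1\otimes\End\tau$. It is a closed subscheme, because $\ad^0\rho\otimes\ad^0\tau$ has no invariants. Its tangent classes come from $\ad^0\rho\oplus\ad\tau$. The two partial traces map $\fb_v$ into the corresponding Borel subalgebras for $\rho$ and $\tau$. Hence $\dim\mathcal T\le(Nm)^2+t(\rho)+t(\tau)$. By Lemma \ref{pres}, each irreducible component of $\Spec R_y$ has an $E[[t]]$-point that is not in $\mathcal T$.

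Let $\fh$ be the Lie algebra of the schematic closure of the image of $G_F$ at such a point. This closure is smooth over $E[[t]]$. So $\fh_0=\fh/t\fh$ contains $1\otimes\fsl_m$, and as an $\fsl_m$-module
\[
\fh_0=(\mathfrak a\otimes1)\oplus(\mathfrak c\otimes\fsl_m),\qquad\mathfrak a,\mathfrak c\subset\End\rho .
\]
The identity $[x\otimes E_{12},x'\otimes E_{23}]=xx'\otimes E_{13}$ shows that $\mathfrak c$ is a subalgebra. It is stable under $G_F$. So it is either $\End\rho$ or the scalars.

In the first case $[\fh_0,\fh_0]=\fsl_{Nm}$, so $\fh\supset\fsl_{Nm}$. Then $\ad^0$ is generically irreducible on the component, as required.

Suppose that $\mathfrak c$ consists of scalars. By Whitehead's lemmas, the embedding $\fsl_m\to\fh_0$ lifts to $\fh$, and after a conjugation congruent to $1$ the lift is constant. The decomposition above then holds for $\fh$, again with $\mathfrak c$ of rank one. So $1\otimes\fsl_m$ is an ideal of $\fh[1/t]$. It is the only ideal isomorphic to $\fsl_m$, as $N^2<m^2-1$. Thus $G_F$ normalizes it, and the point lies in $\mathcal T$. This is a contradiction.
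\end{proof}

\subsection{Auxiliary representations}

We return to the point $\rho_0$ of Section \ref{S3}. Choose a finite Galois extension $L/F^+$ containing $F(\zeta_p)$, with $[L:F(\zeta_p)]$ even, which trivializes $\bar\rho_0$ and $\bar\theta$. Put $\Sigma=\Gal(L/F^+)$.

Every projective $\overline k[\Sigma]$-module has dimension divisible by the $p$-part $|\Sigma|_p$ of $|\Sigma|$. So the semisimplified regular representation is a sum of $|\Sigma|_p$ copies of a representation $\Xi$. The dimension of $\Xi$ is prime to $p$, and its Brauer character vanishes outside the identity. Hence $\Xi$ is self-dual, and $(W\otimes\Xi)^{\mathrm{ss}}$ is a multiple of $\Xi$ for every representation $W$ of $\Sigma$.

Put $m_0=2\dim\Xi$. A point or family is \emph{of type $\Xi$} if its semisimplified reduction is a multiple of the restriction of $\Xi$. In this subsection $F'$ and $F''$ denote CM extensions of $F$ that are linearly disjoint from $L$ over $F$.

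\begin{lemma}\label{seed}
Given $F'$ and a multiple $M$ of $m_0$, there is $F''\supset F'$ with the following property. Over $F''$ there are dense, classical, pro-modular points of rank $M$ and type $\Xi$, of a fixed tame level, with arbitrarily large gaps.
\end{lemma}

\begin{proof}
Let $W$ be the multiple of $\Xi$ of dimension $M/2$. Then $W\oplus W^\vee\bar\epsilon^{1-M}$ is symplectic with multiplier $\bar\epsilon^{1-M}$. We apply \cite[Theorem 3.1.2]{BLGGT}. For odd $p$, it says that any such residual representation becomes the reduction of an $\iota$-ordinary polarizable cuspidal representation of weight zero, over a totally real extension disjoint from a given finite one. The proof there uses a fibre of the Dwork family with nonintegral parameter at $p$, and the cuspidal representation is a twist of Steinberg at the $p$-adic places. Its Galois representation is semisimple and has maximal monodromy at these places. So it is strongly irreducible.

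After a twist and a solvable base change, we obtain a strongly irreducible point of type $\Xi$ on a Hecke algebra $\T$ over some $F''$. Take an irreducible component of $\Spec\T$ through it. Its generic representation is also strongly irreducible. Since the component dominates a component of $\Lambda$, the inertial eigenvalues show that the generic monodromy group contains a maximal torus of $\GL_M$. A connected irreducible subgroup containing a maximal torus is $\GL_M$. So $\ad^0$ is irreducible on a dense open subset. This subset contains classical points with arbitrarily large gaps, since those are Zariski dense.
\end{proof}

\begin{corollary}\label{pot}
Let a family over $F'$ have type $\Xi$, rank divisible by $m_0$ and prime to $p$, and a dense point. Then it is potentially pro-modular.
\end{corollary}

\begin{proof}
Apply Theorem \ref{lift} over the field $F''$ of Lemma \ref{seed}. An involution in $\Gal(L/F(\zeta_p))$ has both eigenvalues $\pm1$ on $\Xi$, which gives assumption (2).
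\end{proof}

To apply Lemma \ref{tensor} we need auxiliary points of unbounded rank over one fixed field.

\begin{proposition}\label{aux}
There are $F'$ and $S$ with the following property. For infinitely many multiples $m$ of $m_0$ prime to $p$, there are dense classical points $\tau$ over $F'$, of rank $m$ and type $\Xi$, with arbitrarily large gaps. They satisfy $t(\tau)=m[F'^+:\Q]$.
\end{proposition}

\begin{proof}
The last assertion follows from Corollary \ref{pot}, Proposition \ref{class} and Lemma \ref{rigid}. Applying Lemma \ref{seed} twice gives $F'$ and $S$ for the ranks $m_0$ and $2m_0$. Fix such a point $\tau_0$ of rank $m_0$. We show that if the assertion holds for some $m>m_0$, then it holds for $m_0m$.

Choose $\tau$ of rank $m$ with gaps so large that $y=\tau_0\otimes\tau$ is classical. It is strongly irreducible by Goursat's lemma. Since $m_0+m<m_0m$, Lemma \ref{tensor} applies. So a component through $y$ has a dense point, and it is potentially pro-modular by Corollary \ref{pot}.

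In particular Lemma \ref{rigid} applies to $y$, and the component is smooth over weight space at $y$. An analytic neighbourhood of $y$ is then the product of a polydisc in weight space and another polydisc. Classical weights with gaps above any given bound are Zariski dense in the first polydisc. So the corresponding points are Zariski dense in the component, and some of them are dense points.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $H^1_f(F,V)\neq0$. Let $\cA$ be the family of Proposition \ref{family}. Restrict it to the field $F'$ of Proposition \ref{aux}, and put $d'=[F'^+:\Q]$. Choose a regular point $\rho$ of $\cA$ that is primitive over $F'$.

By Proposition \ref{aux}, we can choose $\tau$ of rank $m>N$ with $t(\rho)+md'<Nmd'$. We take its gaps so large that $\rho\otimes\tau$ is regular and $\rho_0\otimes\tau$ is classical. The family $\cA\otimes\tau$ is a specialization of a component through $\rho\otimes\tau$. This component has a dense point by Lemma \ref{tensor}. It has type $\Xi$, and its rank $Nm$ is prime to $p$ by \eqref{hyp}. By Corollary \ref{pot} it is potentially pro-modular. Hence $\rho_0\otimes\tau$ is pro-modular over some CM field.

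Over that field, the irreducible constituents of $\rho_0\otimes\tau$ are
\[
\psi\otimes\tau,\qquad B\otimes\tau,\qquad\psi^{-c}\otimes\tau,
\]
of weights $-w$, $0$, $w$. In Proposition \ref{class}, a constituent of positive weight occurs in some $r_i(-j)$ with $j\ge1$. So $\psi^{-c}\otimes\tau(1)$ is also a constituent. Its weight is $w-2\ge0$. Therefore $w=2$, and it equals $B\otimes\tau$.

This forces $n=1$, and $B\psi^c\epsilon^{-1}$ has finite order. Since $B^c=B^{-1}$, it follows that $V$ is a finite order twist of $\Q_p(-1)$. Every class in $H^1_f(F,V)$ is then locally trivial everywhere. By Poitou--Tate duality and Theorem \ref{soule} with $j=2$, we get $H^1_f(F,V)=0$. This contradicts our assumption.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainH2}]
The representation $V=U^*(1)$ is a twist of $r_\iota(\pi^\vee)$, and its Hodge--Tate weights are $\ge1$. Let $w$ be its weight. The Hodge--Tate weights at conjugate embeddings are exchanged by $a\mapsto w-a$, so they all lie in $[1,w-1]$. Thus $w\ge n+1$, and $V\oplus1\oplus\epsilon^{-w}$ is ordinary. Theorem \ref{main} gives $H^1_f(F,V)=0$.

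We also have $H^0(F_v,V)=0$ for all finite $v$. For $v\mid p$ this follows from the Hodge--Tate weights. For $v\nmid p$, purity shows that the weights on $V^{I_v}$ are at least $w-n+1>0$. The Poitou--Tate sequence now gives $H^2(G_{F,S},U)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The two vanishing statements used in the last proof descend along finite extensions. So we may extend the base field.

(1) The first assertion is Theorem \ref{mainH2} with $n=1$. The cohomology of the abelian variety is a sum of algebraic characters. By Weil's theorem, the same holds for a Fermat hypersurface of degree $e$ over $\Q(\zeta_{4e})$. For $j>i+1$, the Hodge--Tate weights of $H^i(j)$ are $\le-2$.

(2) By \cite[Theorem 5.4.1]{BLGGT}, $\Sym^kV_p(C)$ is automorphic over a totally real extension. Over a quadratic CM extension of that field not containing $\zeta_p$, it is a twist of some $r_\iota(\pi)$. It is ordinary, and it is strongly irreducible by Serre's open image theorem. So Theorem \ref{mainH2} applies with $n=k+1$. For $j>i+1$, the representation $H^i(C^r)(j)$ is a sum of representations $\Sym^kV_p(C)(j')$ with $k\le r$ and $j'\ge2$.

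(3) Take $j$ large and divisible by $p-1$. The coinvariants of the $j$-th twist of the second Iwasawa cohomology module are $H^2(G_{F,S},-)$ of a lattice in $r_\iota(\pi)\otimes\eta(j)$. This group is finite by Theorem \ref{mainH2}, so the module is torsion.

(4) The character $\Q_p(\boldsymbol m)$ is unramified outside $p$ and has Hodge--Tate weights $-m_1$ and $-m_2$. By (1), $H^2(O_K[1/p],\Z_p(\boldsymbol m))$ is finite. Part (1) of the main theorem of \cite{Is} gives $\kappa_{\boldsymbol m}\ne0$.
\end{proof}

\end{document}
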